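# Dirichlet Process Mixtures Attain the Exact Minimax Rates for Bounded Normal Means: The Empirical Bayes and Compound Cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dirichlet process (DP) mixture of normals is the standard Bayesian model for a collection of noisily observed means. For bounded means and known noise variance, the best available guarantee for its posterior is the squared Hellinger rate $(\log n)^2/n$, obtained in 2001, whereas the minimax rate is $\log n/(n\log\log n)$. We close this gap. Every fixed DP prior whose base density is bounded above and below on the parameter interval attains the minimax rate, and it attains the local minimax rate at every mixing distribution. Its Bayes rule has total regret $O((\log n/\log\log n)^2)$, the optimal order, in both the empirical Bayes and the compound decision problem. The proofs rest on two properties of the prior. The first $N$ canonical moments of a DP have a joint density within a factor $C^N$ of a product of Beta densities. As a consequence, the DP mixture prior satisfies a doubling inequality on all Hellinger balls.

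## 1 Introduction

Many studies produce one noisy measurement of each of a large number of related quantities, such as the effects of schools, hospitals or genes. Each quantity can be estimated more accurately by learning the distribution of all of them. Robbins (1951), who introduced this compound decision problem, also suggested solving it with a fully Bayesian rule. The usual modern form of that suggestion places a Dirichlet process prior on the unknown distribution (Ferguson, 1973; Antoniak, 1974; Escobar, 1994).

The resulting rule is admissible and needs no tuning to the sample size. Its known frequentist guarantees, however, miss the optimal ones by logarithmic factors. These factors arise because existing proofs charge the posterior for the whole prior mass of a small neighbourhood of the truth. We show that, for bounded normal means with known variance, the procedure itself does not pay them.

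### 1.1 Paper outline

Section 1.3 states the problem and reviews earlier work. Section 2 gives the background on canonical moments. Section 3 describes the Bayes procedure, the effective dimension that governs its risk, and the method of proof. Section 4 contains the results, and Section 5 discusses their scope. All proofs are in the Appendix.

### 1.2 Notation

After a translation, the parameter interval is $\Theta=[0,M]$. Let $\mathcal P$ be the set of probability measures on $\Theta$. Write $\phi$ for the standard normal density and $\phi_\theta=\phi(\cdot-\theta)$. For $P\in\mathcal P$, the mixture density and the Bayes rule are

$$f_P(x)=\int\phi_\theta(x)\,P(d\theta),\qquad \tau_P(x)=\frac{1}{f_P(x)}\int\theta\,\phi_\theta(x)\,P(d\theta)=x+\frac{f_P'(x)}{f_P(x)}.$$

We use the Hellinger and chi-square distances

$$d(P,G)^2=\int\big(\sqrt{f_P}-\sqrt{f_G}\big)^2,\qquad \chi(P,G)^2=\int\frac{(f_P-f_G)^2}{f_G},$$

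and put $B(G,\varepsilon)=\{P\in\mathcal P:d(P,G)\le\varepsilon\}$. The integral of $T$ against $P$ is $P(T)$. The letters $C,c$ denote positive constants that depend only on $M$ and the prior, and may change from line to line.

### 1.3 The Empirical Bayes and Compound Problems

We observe independent $X_i\sim\mathcal N(\theta_i,1)$, $i=1,\dots,n$, in one of two settings.

- **Empirical Bayes:** the $\theta_i$ are i.i.d. from an unknown $G\in\mathcal P$.
- **Compound:** $\theta\in\Theta^n$ is fixed, and $G=G_\theta=\frac1n\sum_i\delta_{\theta_i}$.

In both, we wish to estimate $f_G$, and to estimate the $\theta_i$ almost as well as an oracle that knows $G$.

**Minimax theory.** Polyanskiy and Wu (2021) proved lower bounds of order $\log n/(n\log\log n)$ for the squared Hellinger risk, and of order $(\log n/\log\log n)^2$ for the total regret in both settings. Chen and Wu (2026) showed that the first bound is attained. They also proved a sharp inequality between regret and Hellinger distance, improving that of Jiang and Zhang (2009). Hundrieser and Manole (2026) showed that the nonparametric maximum likelihood estimator (NPMLE) is minimax in Hellinger distance, and Zhang and Volgushev (2026) studied its adaptation to finite mixtures. None of these results concerns a Bayesian procedure.

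**Posterior contraction.** Ghosal and van der Vaart (2001, Theorem 5.1) obtained the squared Hellinger rate $(\log n)^2/n$ for DP mixtures with compactly supported mixing distribution. Ignatiadis and Kankanala (2026) obtained the same rate in the compound setting, answering a question of van der Vaart (2019). For Poisson mixtures, Favaro and Fortini (2026) obtained a rate that exceeds the minimax rate by a factor $\log n$. They showed that this factor cannot be removed by sharpening the usual uniform prior mass condition.

**Bayes compound rules.** Datta (1991) proved that fully Bayesian rules have total regret $o(n)$. Cannella et al. (2026) gave regret bounds for hierarchical Bayes rules in the empirical Bayes setting. Ignatiadis and Kankanala (2026) showed that the DP rule is admissible, while the NPMLE plug-in rule is not. They also showed that its root mean squared error exceeds that of the best permutation equivariant rule by $O(n^{-1/2}\log^{5/2}n)$.

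**Random moments.** A uniformly distributed point of the moment space has independent Beta canonical moments (Chang, Kemperman and Studden, 1993). Related changes of variables underlie the matrix models of Dumitriu and Edelman (2002) and Killip and Nenciu (2004). The closest result to our Theorem 4.1 is due to Nakano, Trinh and Trinh (2026, Theorem 4.4). They show that certain Jacobi matrices built from independent Beta variables have a DP as spectral measure, with a special base measure. Theorem 4.1 is a two-sided comparison that holds for general base densities, and its proof does not use their identity.

## 2 Canonical Moments

Let $m_l(P)=P(\theta^l)$. Among the measures in $\mathcal P$ that share the first $l-1$ moments of $P$, the $l$-th moment ranges over an interval $[m_l^-,m_l^+]$. Put

$$u_l=m_l-m_l^-,\qquad v_l=m_l^+-m_l,\qquad r_l=u_l+v_l .$$

The $l$-th canonical moment is $p_l=u_l/r_l$, and $q_l=1-p_l$. When $r_l=0$, we allow $p_l$ to be any number in $[0,1]$. We use four classical facts; see Karlin and Shapley (1953) and Dette and Studden (1997).

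**(M1)** Every sequence $p\in[0,1]^{\mathbb N}$ is a canonical moment sequence of exactly one $P\in\mathcal P$, and $r_l=M^l\prod_{i<l}p_iq_i$. The moment $m_l$ depends only on $p_1,\dots,p_l$, and $\partial m_l/\partial p_l=r_l$.

**(M2)** Let $\mathcal T_l^\pm$ be the set of polynomials $\pm\prod_{j=1}^l(\theta-t_j)$, with all $t_j\in\Theta$, that are nonnegative on $\Theta$. The set $\mathcal T_l=\mathcal T_l^+\cup\mathcal T_l^-$ generates the cone of polynomials of degree at most $l$ that are nonnegative on $\Theta$. Moreover,

$$u_l(P)=\min_{T\in\mathcal T_l^+}P(T),\qquad v_l(P)=\min_{T\in\mathcal T_l^-}P(T).$$

**(M3)** Put $\zeta_j=q_{j-1}p_j$, with $q_0=1$. Give a Dyck path the weight obtained by multiplying a factor $\zeta_j$ for each up-step that ends at height $j$. Then $m_l/M^l$ is the total weight of the Dyck paths of length $2l$. This is the path expansion (Flajolet, 1980) of the Stieltjes continued fraction.

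**(M4)** Each interior point $(c_0,\dots,c_{2m-1})$ of the cone of moment vectors of finite measures on $\Theta$ belongs to exactly one measure $\sum_{i=1}^mw_i\delta_{x_i}$ with $w_i>0$ and $0<x_1<\dots<x_m<M$. This correspondence is a bijection, and the map $(w,x)\mapsto(c_0,\dots,c_{2m-1})$ has Jacobian $\prod_iw_i\prod_{i<j}(x_j-x_i)^4$. For a probability measure,

$$\det(m_{i+j})_{0\le i,j<m}=\prod_{i=1}^{m-1}u_{2i}.$$

## 3 Methodology

### 3.1 The Posterior and the Bayes Rule

The working model draws $P\sim\Pi=\mathrm{DP}(\alpha,H)$ and then draws the $\theta_i$ independently from $P$. The posterior is

$$\Pi(dP\mid X)\propto\prod_{i=1}^nf_P(X_i)\,\Pi(dP).$$

Let $\bar P$ be the posterior mean of $P$, and let $\bar P_{-i}$ be the posterior mean computed without $X_i$. Both $f_P$ and $\tau_Pf_P$ are linear in $P$. The Bayes rule therefore has the leave-one-out form noted by Datta (1991):

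$$\hat\theta_i=\int\tau_P(X_i)\,\Pi(dP\mid X)=\tau_{\bar P_{-i}}(X_i).\tag{1}$$

### 3.2 The Effective Dimension

Normal noise damps the $l$-th moment by roughly $1/\sqrt{l!}$. We therefore put $\bar r_l=r_l/\sqrt{l!}$ and count the moments that remain free at a given resolution.

**Definition 3.1.** For $G\in\mathcal P$ and $\varepsilon>0$, let

$$\kappa(G,\varepsilon)=\min\{l\ge1:\bar r_l(G)\le\varepsilon\},\qquad \kappa_n(G)=\kappa(G,n^{-1/2}).$$

The function $\kappa(G,\cdot)$ is nonincreasing. By (M1), $\bar r_{l+1}=\bar r_l\,Mp_lq_l/\sqrt{l+1}$, so

$$\bar r_l\le C\,2^{\,j-l}\,\bar r_j\qquad\text{for all } l\ge j.\tag{2}$$

Also $r_l\le4(M/4)^l$, with equality for the arcsine law, whose canonical moments all equal $1/2$. Hence

$$\sup_{G\in\mathcal P}\kappa_n(G)=(1+o(1))\frac{\log n}{\log\log n}.\tag{3}$$

If $G$ has at most $s$ atoms, then $u_{2s}=0$ by (M2), and so $\kappa_n(G)\le2s+1$.

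### 3.3 Prior Mass Ratios

Ghosal, Ghosh and van der Vaart (2000, Theorem 2.4) showed that contraction rates can be derived from ratios of prior masses of concentric balls. In regular parametric models this removes the logarithmic factor. For a DP mixture, the difficulty is to bound such a ratio when the two masses are much smaller than the permitted error.

Canonical moments make this possible. With $k=\kappa(G,\varepsilon)$, they fall into three groups on $B(G,2\varepsilon)$.

1. Those with index below $k-C\sqrt k$ are nearly fixed. The mixture density is almost linear in them, and their prior density is almost constant.
2. Those with index above $k+C\sqrt k$ have a negligible effect on the mixture density.
3. The remaining $O(\sqrt k)$ coordinates can be fixed to high accuracy at a relative prior cost of $e^{O(\sqrt k)}$ each.

The ratio is therefore $e^{O(k)}$.

## 4 Contraction and Regret of the Dirichlet Process Posterior

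### 4.1 Targets & Assumptions

The following condition is in force throughout.

**Assumption 4.1.** The concentration parameter $\alpha>0$ is fixed. The base measure $H\in\mathcal P$ has a Lebesgue density $h$ that is bounded above and bounded away from zero on $\Theta$.

Nothing is assumed about $G\in\mathcal P$. It may have atoms at the endpoints, and it may depend on $n$.

In the empirical Bayes case, the total regret is

$$\mathrm{Reg}_n^{\rm EB}(G)=\mathbb E\|\hat\theta-\theta\|^2-n\,\mathbb E\big(\tau_G(X_1)-\theta_1\big)^2.$$

In the compound case, it is

$$\mathrm{Reg}_n^{\rm C}(\theta)=\mathbb E_\theta\|\hat\theta-\theta\|^2-\inf_t\mathbb E_\theta\|t(X)-\theta\|^2 .$$

The infimum is over all permutation equivariant rules $t$, which may be chosen with knowledge of $G_\theta$. This class contains the separable oracle $(\tau_{G_\theta}(X_i))_i$.

### 4.2 Main results

The first result concerns the prior alone. Let $\beta_l$ be the $\mathrm{Beta}(\alpha+1,\alpha+1)$ law for odd $l$, and the $\mathrm{Beta}(\alpha,\alpha+2)$ law for even $l$.

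**Theorem 4.1 (Canonical moments).** For every $N\ge1$ and every Borel set $A\subset[0,1]^N$,

$$C^{-N}(\beta_1\otimes\dots\otimes\beta_N)(A)\le\Pi\big((p_1,\dots,p_N)\in A\big)\le C^N(\beta_1\otimes\dots\otimes\beta_N)(A).$$

The comparison holds up to the boundary of the moment space, which is why no condition on $G$ is needed later. As a check, take $M=\alpha=N=1$ and $H$ uniform. The density of the mean is then $\frac e\pi\sin(\pi x)\,x^{-x}(1-x)^{-(1-x)}$ (Diaconis and Kemperman, 1996), which is indeed comparable to $x(1-x)$.

**Theorem 4.2 (Doubling).** For every $G\in\mathcal P$ and every $\varepsilon>0$,

$$0<\Pi\big(B(G,2\varepsilon)\big)\le e^{C\kappa(G,\varepsilon)}\,\Pi\big(B(G,\varepsilon)\big).$$

At every centre and every scale, the prior thus grows no faster than Lebesgue measure in dimension $C\kappa(G,\varepsilon)$. The next theorem turns this into a rate. Its hypothesis covers both settings of Section 1.3.

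**Theorem 4.3 (Contraction).** Let $X_1,\dots,X_n$ be independent, with densities whose average is $f_G$ for some $G\in\mathcal P$. Put $\varepsilon_n^2=\kappa_n(G)/n$. Then, for all $t\ge C$,

$$\mathbb E\,\Pi\big(d(P,G)>t\varepsilon_n\mid X\big)\le e^{-ct^2\kappa_n(G)}.$$

In particular, $\mathbb E\,d(\bar P,G)^2\le C\varepsilon_n^2$ and $\mathbb E\,d(\bar P,G)^4\le C\varepsilon_n^4$.

The same effective dimension controls the regret of the rule (1).

**Theorem 4.4 (Empirical Bayes).** For all $n\ge2$ and $G\in\mathcal P$,

$$\mathrm{Reg}_n^{\rm EB}(G)\le C\kappa_n(G)^2.$$

**Theorem 4.5 (Compound).** For all $n\ge2$ and $\theta\in\Theta^n$,

$$\mathrm{Reg}_n^{\rm C}(\theta)\le C\kappa_n(G_\theta)^2.$$

In Theorem 4.5 the working model is misspecified, since the means are not drawn from any distribution. This affects only the constant in the bound.

### 4.3 Special cases

Combining the theorems with (3) gives the worst-case rates.

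**Corollary 4.1.** Uniformly over $G\in\mathcal P$ and $\theta\in\Theta^n$, the posterior contracts at the squared Hellinger rate $\log n/(n\log\log n)$. Moreover, for $n\ge3$,

$$\sup_{G\in\mathcal P}\mathrm{Reg}_n^{\rm EB}(G)+\sup_{\theta\in\Theta^n}\mathrm{Reg}_n^{\rm C}(\theta)\le C\Big(\frac{\log n}{\log\log n}\Big)^2.$$

No procedure improves on these orders, by Polyanskiy and Wu (2021, Theorems 1 and 20, and Proposition 3). On the root mean squared error scale of Ignatiadis and Kankanala (2026), the corollary replaces $n^{-1/2}\log^{5/2}n$ by $n^{-1/2}\log n/\log\log n$.

The same prior does better on simpler instances.

**Corollary 4.2.** If $\theta\in\Theta^n$ takes at most $s$ distinct values, then $\mathrm{Reg}_n^{\rm C}(\theta)\le Cs^2$.

The total regret is then bounded in $n$, with no condition on the separation or the frequencies of the values. Finally, the rate in Theorem 4.3 is locally optimal at every $G$.

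**Proposition 4.1.** For every $G\in\mathcal P$ and $n\ge1$, with $\varepsilon_n^2=\kappa_n(G)/n$,

$$\inf_{\hat f}\ \sup_{P\in B(G,\varepsilon_n)}\mathbb E_P\int\Big(\sqrt{\hat f}-\sqrt{f_P}\Big)^2\ge c\,\varepsilon_n^2 .$$

Here $\hat f$ ranges over all density estimators based on $n$ i.i.d. observations from $f_P$.

## 5 Conclusion

For bounded normal means, an ordinary Dirichlet process prior gives a posterior that is locally minimax at every mixing distribution, up to a constant. Its Bayes rule is admissible and has regret of the minimax order.

The proofs use that the parameter is one-dimensional, that the base measure has compact support, and that the noise variance is known. They make no claim about multivariate mixtures, normal base measures or priors on the variance. We have not optimised the dependence of the constants on $M$. Theorem 4.1 does not involve the normal kernel, so it is available for other mixture models on an interval.

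# Appendix

## A Outline

Appendix B describes Hellinger balls in canonical coordinates. It is deterministic and does not involve the prior. Appendix C proves the results of Section 4 in the order in which they were stated.

## B Hellinger Balls in Canonical Coordinates

The comparison of $\chi$ with $d$ for bounded normal mixtures is due to Jia, Polyanskiy and Wu (2023). We need a slightly stronger form.

**Lemma B.1.** For all $P,G\in\mathcal P$,

$$\int\frac{(f_P-f_G)^2}{f_G}\Big(1+\frac{f_P}{f_G}\Big)\le C\,d(P,G)^2.$$

In particular, $d(P,G)\le\chi(P,G)\le C\,d(P,G)$.

*Proof.* Let $\ell=\log(f_P/f_G)$, so that $|\ell'|=|\tau_P-\tau_G|\le M$. Where $\ell\le6M^2+1$, the integrand is at most $C(\sqrt{f_P}-\sqrt{f_G})^2$. Elsewhere it is at most $2f_P^3/f_G^2$.

Every mixture satisfies $e^{-M|x|-M^2/2}\le f_P(x)/\phi(x)\le e^{M|x|}$. With $x'=x-6M\,\mathrm{sgn}(x)$, this gives

$$\frac{f_P(x)^3}{f_G(x)^2}\le\phi(x)\,e^{5M|x|+M^2}\le e^{26M^2}f_P(x').$$

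If $\ell(x)>6M^2+1$, then $\ell(x')>1$, so $f_P(x')\le C(\sqrt{f_P}-\sqrt{f_G})^2(x')$. The map $x\mapsto x'$ is a translation on each half-line, and integrating finishes the proof. ∎

Let $\mathrm{He}_l$ be the monic Hermite polynomials for $\phi$. Comparing mixtures through their Hermite expansions is standard; see Wu and Yang (2020).

For a polynomial $T$, put $\tilde T(x)=\mathbb E\,T(x+\mathrm iZ)$ with $Z\sim\mathcal N(0,1)$. For every real $\theta$,

$$\tilde T(x)=\sum_j\frac{T^{(j)}(\theta)}{j!}\,\mathrm{He}_j(x-\theta).$$

Suppose that $\pm T$ is monic of degree $l$, with all roots within distance $M$ of $\theta$. Then $|T^{(l-t)}(\theta)|\le l!\,M^t/t!$, and orthogonality gives

$$\int\tilde T\phi_\theta=T(\theta),\qquad\int\tilde T^2\phi_\theta=\sum_j\frac{T^{(j)}(\theta)^2}{j!}\le l!\sum_t\frac{(M^2l)^t}{(t!)^2}\le l!\,e^{2M\sqrt l}.\tag{4}$$

**Lemma B.2.** For all $P,G\in\mathcal P$ and $l\ge1$,

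$$\bar r_l(G)\,|p_l(P)-p_l(G)|\le e^{M\sqrt l}\chi(P,G),\qquad|\bar r_l(P)-\bar r_l(G)|\le2e^{M\sqrt l}\chi(P,G).$$

Moreover, for each $R\ge1$ there is a constant $C_R$ such that $d(P,G)\le R\varepsilon$ implies $\kappa(P,\varepsilon/R)\le C_R\,\kappa(G,\varepsilon)$.

*Proof.* For $T\in\mathcal T_l$, (4) and the Cauchy–Schwarz inequality give

$$|P(T)-G(T)|=\Big|\int\tilde T\,(f_P-f_G)\Big|\le\sqrt{l!}\,e^{M\sqrt l}\chi(P,G).$$

By (M2), the same bound holds for $|u_l(P)-u_l(G)|$ and $|v_l(P)-v_l(G)|$. This proves the second inequality. The first follows from the identity

$$r_l(G)\big(p_l(P)-p_l(G)\big)=p_l(P)\big(v_l(G)-v_l(P)\big)-q_l(P)\big(u_l(G)-u_l(P)\big).$$

For the last claim, let $k=\kappa(G,\varepsilon)$. Then $\bar r_k(P)\le CR\,e^{M\sqrt k}\varepsilon$. By (2), $\kappa(P,\varepsilon/R)\le k+C(\sqrt k+\log R)$. ∎

For the rest of this appendix, fix $G$ and a canonical moment sequence $p^0$ of $G$. Write $\bar r_l^0=\bar r_l(G)$ and $\Delta_l=p_l-p_l^0$. Let $\|\cdot\|$ be the norm of $L^2(\omega)$, where $\omega=\phi^2/f_G$.

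Put $\mathsf e_l=\mathrm{He}_l/\sqrt{l!}$ and $\bar m_l=m_l/\sqrt{l!}$. For the measure $P$ with canonical moments $p$, define

$$F(p)=\frac{f_P-f_G}{\phi}=\sum_{l\ge1}\big(\bar m_l(p)-\bar m_l(p^0)\big)\mathsf e_l ,\qquad\text{so that}\quad\|F(p)\|=\chi(P,G).$$

Let $\mu$ be the mean of $G$. Jensen's inequality gives $f_G(x)\ge\phi(x)e^{\mu x-M^2/2}$, and hence $\omega\le e^{M^2}\phi_{-\mu}$. Applying (4) to the monomial of degree $l$ at the point $-\mu$ yields

$$\|\mathsf e_l\|\le Ce^{M\sqrt l}.\tag{5}$$

**Lemma B.3.** Write $\partial_j=\partial/\partial p_j$. For $i\le j\le l$,

$$|\partial_j\bar m_l|+p_iq_i\,|\partial_i\partial_j\bar m_l|\le\bar r_j(p)\,4^{\,j-l}e^{C\sqrt l}.\tag{6}$$

Consequently, there is a constant $C_1\ge M$ such that, for $i\le j$,

$$\|\partial_jF\|+p_iq_i\,\|\partial_i\partial_jF\|\le\bar r_j(p)\,e^{C_1\sqrt j}.\tag{7}$$

*Proof.* In (M3), only paths that reach height $j$ depend on $p_j$. With $t=l-j$, the reflection principle bounds their number by $\binom{2l}{t}\le(2l)^t/t!$.

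The weight of such a path is a monomial in $p_1,q_1,p_2,q_2,\dots$. It has degree at most $l$ in each pair $(p_i,q_i)$, and it is divisible by $\prod_{i<j}p_iq_i=M^{-j}r_j$. Applying $\partial_j$ produces at most $l$ signed monomials, each still divisible by this product. Applying $p_iq_i\partial_i$ to one of them multiplies it by a number of absolute value at most $l$.

Since $l!/j!\ge(l/e)^t$, the left side of (6) is at most

$$2l^2\,\bar r_j\,\frac{(2M\sqrt{el})^t}{t!}\le2l^2\,\bar r_j\,4^{-t}e^{8M\sqrt{el}}.$$

This proves (6). To obtain (7), multiply by (5), use $\sqrt l\le\sqrt j+\sqrt t$, and sum over $t\ge0$. ∎

The series for $F$ and for each of its first derivatives converge uniformly, so these functions are continuous in the product topology.

We compare two sequences $p,p'$ by *telescoping*, that is, by passing through $(p_1,\dots,p_j,p'_{j+1},p'_{j+2},\dots)$ for $j=0,1,2,\dots$. The $j$-th step changes only coordinate $j$, and $\bar r_j$ equals $\bar r_j(p)$ throughout that step. Thus (7) gives

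$$\|F(p')-F(p)\|\le\sum_j\bar r_j(p)\,|p_j'-p_j|\,e^{C_1\sqrt j}.\tag{8}$$

Now fix $\varepsilon>0$. For a constant $A_0\ge2$ to be chosen, set

$$k=\kappa(G,\varepsilon),\quad J=\lceil A_0\sqrt k\rceil,\quad N=\max(k-J,0),\quad L=k+J,\quad\Lambda=2e^{C_1\sqrt L}.$$

Define the intervals and the box

$$I_l(\delta)=\{x\in[0,1]:\bar r_l^0\,|x-p_l^0|\le\delta\},\qquad\mathcal R=\{p:\ p_l\in I_l(\Lambda\varepsilon)\text{ for all }l\le L\}.$$

Split each sequence as $p=(a,b)$ with $a=(p_1,\dots,p_N)$, and likewise $p^0=(a^0,b^0)$. Let $\mathsf A:\mathbb R^N\to L^2(\omega)$ be the derivative of $F$ with respect to $a$ at $p^0$. Let $\tilde p=(a,\tilde b)$ be obtained from $p$ by replacing $p_l$ with $p_l^0$ for all $l>L$.

**Lemma B.4.** The constant $A_0$ can be chosen, depending only on $M$, so that the following hold.

(i) We have $\sum_{l\le N}\Lambda\varepsilon/(\bar r_l^0p_l^0q_l^0)\le1/4$.

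(ii) If $\|F(p)\|\le2\varepsilon$, then $p\in\mathcal R$ and $\|F(\tilde p)-F(p)\|\le\varepsilon/16$.

(iii) For every $p$, we have $\|F(p)\|\le\Lambda\sum_{l\le L}\bar r_l^0|\Delta_l|+\varepsilon/16$.

(iv) For $p\in\mathcal R$, we have $\|F(a,b)-F(a^0,b)-\mathsf A(a-a^0)\|\le\varepsilon/16$.

*Proof.* Since $\log(L\Lambda^3)\le C(\sqrt k+\sqrt J)\le CJ/\sqrt{A_0}$, taking $A_0$ large makes $L\Lambda^32^{-J}$ smaller than any prescribed constant, uniformly in $k$. Each step below uses this.

(i) If $1\le l\le N$, then $l+1\le k-1$ and $\bar r^0_{k-1}>\varepsilon$. By (2),

$$\bar r_l^0p_l^0q_l^0\ge\bar r_{l+1}^0/M\ge c\,2^{k-l}\varepsilon.$$

Therefore

$$\sum_{l\le N}\frac{\Lambda\varepsilon}{\bar r_l^0p_l^0q_l^0}\le C\Lambda2^{-J},\tag{9}$$

which proves (i).

(ii) and (iii) By (2), every sequence $p$ satisfies

$$\sum_{j>L}\bar r_j(p)\,e^{C_1\sqrt j}\le C\Lambda2^{-J}\,\bar r_k(p).\tag{10}$$

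If $\|F(p)\|\le2\varepsilon$, then Lemma B.2 gives $p\in\mathcal R$ and $\bar r_k(p)\le3\Lambda\varepsilon$. So (ii) follows from (8) and (10). Applying the same two bounds with base point $p^0$, where $\bar r_k^0\le\varepsilon$, proves (iii).

(iv) Let $a^t=a^0+t(a-a^0)$. The expression to be bounded equals

$$\int_0^1\sum_{i\le N}\Delta_i\big[\partial_iF(a^t,b)-\partial_iF(p^0)\big]\,dt.$$

Telescope the bracket with base point $p^0$. All intermediate points lie in $\mathcal R$. By (i), at these points $\bar r_i\le C\bar r_i^0$ and $p_iq_i\ge c\,p_i^0q_i^0$ for every $i\le N$. By (7), the norm of the bracket is then at most

$$\sum_{j>i}|\Delta_j|\frac{\bar r_j^0e^{C_1\sqrt j}}{p_i^0q_i^0}+C\sum_{j\le i}|\Delta_j|\frac{\bar r_i^0e^{C_1\sqrt i}}{p_j^0q_j^0}.$$

Multiply by $|\Delta_i|$ and sum over $i\le N$. By (9) and (10), the total is at most

$$C\Big(\sum_{i\le N}\frac{|\Delta_i|}{p_i^0q_i^0}\Big)\Big(\sum_{j\ge1}\bar r_j^0|\Delta_j|e^{C_1\sqrt j}\Big)\le CL\Lambda^32^{-J}\varepsilon\le\frac\varepsilon{16}.\qquad∎$$

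## C Proofs

### C.1 Proof of Theorem 4.1

Canonical moments are invariant under rescaling, so take $M=1$. It suffices to treat odd $N=2m-1$, since the even case follows by integrating out one coordinate. In this proof, $\approx$ means equality up to a factor between $C^{-m}$ and $C^m$.

**Step 1: the Gamma process.** Let $\Gamma=\sum w\,\delta_x$, where the sum runs over the points $(w,x)$ of a Poisson process with intensity

$$\nu(dw,dx)=\alpha h(x)\,e^{-w}w^{-1}\,dw\,dx.$$

The total mass $|\Gamma|$ has the $\mathrm{Gamma}(\alpha)$ law. It is independent of $\Gamma/|\Gamma|$, which has law $\Pi$ (Ferguson, 1973).

For a finite measure $S$, let $\mathbf c(S)=(c_0,\dots,c_N)$ be its moment vector. We regard any vector $\mathbf c$ as a linear functional on polynomials of degree at most $N$, and put

$$D(\mathbf c)=\det(c_{i+j})_{0\le i,j<m},\qquad s(\mathbf c)=\min_{T\in\mathcal T_N}\mathbf c(T).$$

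By (M2), the interior of the moment cone is $\mathcal C=\{s>0\}$. We will show that $\mathbf c(\Gamma)$ has a density $\varrho$ with

$$\varrho(\mathbf c)\approx s(\mathbf c)^\alpha D(\mathbf c)^{-2}\qquad\text{for almost every }\mathbf c\in\mathcal C\text{ with }1\le c_0\le2.\tag{11}$$

For an $m$-atomic measure $S$, we have $D(S):=D(\mathbf c(S))=\prod_iw_i\prod_{i<j}(x_j-x_i)^2$. So (M4) gives $\prod_iw_i^{-1}dw_i\,dx_i=D(\mathbf c)^{-2}d\mathbf c$. The multivariate Mecke formula (Last and Penrose, 2017, Theorem 4.4) then says that, for measurable $\Phi\ge0$,

$$\mathbb E\sum_{S}\Phi(S,\Gamma-S)=\int_{\mathcal C}\mathbb E\,\Phi(S_{\mathbf c'},\Gamma)\,\frac{\lambda(\mathbf c')}{D(\mathbf c')^2}\,d\mathbf c'.\tag{12}$$

Here $S$ runs over the sums of $m$ distinct atoms of $\Gamma$, the measure $S_{\mathbf c'}$ is the one given by (M4), and $\lambda(\mathbf c')=e^{-c_0'}\prod_i\alpha h(x_i)$. Note that $\lambda(\mathbf c')\approx1$ when $c_0'\le2$.

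By the Cauchy–Binet formula, $Q(S)=D(S)/D(\Gamma)$ is a probability distribution on the possible choices of $S$.

**Step 2: the lower bound.** For a test function $\psi\ge0$, write $\psi(\mathbf c(\Gamma))=\sum_S\psi(\mathbf c(\Gamma))Q(S)$ and apply (12). This shows that $\mathbf c(\Gamma)$ has the density

$$\varrho(\mathbf c)=\mathbb E\Big[\mathbf 1\{\mathbf c'\in\mathcal C\}\frac{\lambda(\mathbf c')}{D(\mathbf c')D(\mathbf c)}\Big],\qquad\mathbf c'=\mathbf c-\mathbf c(\Gamma).$$

Every $T\in\mathcal T_N$ satisfies $0\le T\le1$ on $[0,1]$, so $|\Gamma|<s(\mathbf c)$ implies $\mathbf c'\in\mathcal C$. In that case $D(\mathbf c')\le D(\mathbf c)$, because the two Hankel matrices are positive definite and ordered. Since $s(\mathbf c)\le2$, we have $\mathbb P(|\Gamma|<s(\mathbf c))\ge c\,s(\mathbf c)^\alpha$. This proves the lower bound in (11).

**Step 3: the upper bound.** Let $K_{\mathbf c}(x)=\mathbf x^\top(c_{i+j})^{-1}\mathbf x$, where $\mathbf x=(1,x,\dots,x^{m-1})^\top$. Under $Q$, the atom $(w,x)$ belongs to $S$ with probability

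$$1-\frac{D(\Gamma-w\delta_x)}{D(\Gamma)}=w\,K_{\mathbf c(\Gamma)}(x).$$

Let $\eta$ be the binary entropy function, extended by zero to $(1,\infty)$. Jensen's inequality and subadditivity of entropy give

$$\sum_SQ(S)^2\ge e^{-\mathrm{Ent}(Q)}\ge\exp\Big(-\sum_{(w,x)\in\Gamma}\eta\big(wK_{\mathbf c(\Gamma)}(x)\big)\Big).$$

Hence

$$\psi(\mathbf c(\Gamma))\le\sum_S\psi(\mathbf c(\Gamma))\,Q(S)^2\prod_{(w,x)\in\Gamma}e^{\eta(wK_{\mathbf c(\Gamma)}(x))}.$$

Apply (12) to the right side. The factor $D(S)^2$ cancels, and the atoms of $S$ contribute at most $2^m$ to the product. So, for almost every $\mathbf c$,

$$\varrho(\mathbf c)\le\frac{C^m}{D(\mathbf c)^2}\,\mathbb E\Big[\mathbf 1\{\mathbf c-\mathbf c(\Gamma)\in\mathcal C\}\prod_{(w,x)\in\Gamma}e^{\eta(wK_{\mathbf c}(x))}\Big].$$

Choose $T\in\mathcal T_N$ with $\mathbf c(T)=s(\mathbf c)$. On the event in the indicator, every atom satisfies $wT(x)\le s(\mathbf c)$. Use the identity $\mathbb E\prod g=\exp\int(g-1)\,d\nu$ with $g=e^{\eta(wK_{\mathbf c})}\mathbf 1\{wT\le s(\mathbf c)\}$. The expectation is then at most

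$$\exp\Big(\alpha\int_0^1\big(e^{\eta(u)}-1\big)\frac{du}u-\nu\{wT(x)>s(\mathbf c)\}\Big).$$

The first integral is a finite absolute constant. For all $z>0$ we have $\int_z^\infty e^{-w}w^{-1}dw\ge\log(1/z)-1$. Therefore

$$\nu\{wT(x)>s(\mathbf c)\}\ge\alpha\Big(\int_0^1h\log T-\log s(\mathbf c)-1\Big)\ge-\alpha\log s(\mathbf c)-Cm.$$

The last step holds because $h$ is bounded and $T$ is a product of $N$ factors $|x-t_j|$. This completes the proof of (11).

**Step 4: change of variables.** Let $\rho$ be the density of the moment vector $\mathbf m=(m_1,\dots,m_N)$ of $\Gamma/|\Gamma|$, and let $\gamma_\alpha$ be the $\mathrm{Gamma}(\alpha)$ density. By independence,

$$\varrho(c_0,c_0\mathbf m)=\gamma_\alpha(c_0)\,c_0^{-N}\rho(\mathbf m).$$

Since $s$ and $D$ are homogeneous, (11) gives $\rho(\mathbf m)\approx s(1,\mathbf m)^\alpha D(1,\mathbf m)^{-2}$. By (M1), (M2) and (M4),

$$s=r_N\min(p_N,q_N)\approx\prod_{l\le N}p_lq_l,\qquad D=\prod_{i=1}^{m-1}r_{2i}p_{2i},\qquad\det\frac{\partial\mathbf m}{\partial p}=\prod_{l\le N}r_l=\prod_{i=1}^{m-1}r_{2i}^2p_{2i}q_{2i}.$$

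The density of $(p_1,\dots,p_N)$ is therefore

$$\approx\ \prod_{l\le N}(p_lq_l)^\alpha\prod_{i=1}^{m-1}\frac{q_{2i}}{p_{2i}}.$$

Up to a normalising constant that is $\approx1$, this is the density of $\beta_1\otimes\dots\otimes\beta_N$. ∎

### C.2 Proof of Theorem 4.2

It suffices to prove

$$0<\Pi\big(\chi(P,G)\le2\varepsilon\big)\le e^{Ck}\,\Pi\big(\chi(P,G)\le\varepsilon\big),\qquad k=\kappa(G,\varepsilon).\tag{13}$$

Indeed, by Lemma B.1 and the monotonicity of $\kappa$, a bounded number of applications of (13) gives the theorem.

We use the notation of Lemma B.4. Let $\mathcal I=\prod_{l\le N}I_l(\Lambda\varepsilon)$. By part (i), this box is symmetric about $a^0$. Also by part (i), the density of $\beta_1\otimes\dots\otimes\beta_N$ varies on $\mathcal I$ by a bounded factor. Put

$$\mathcal K=\{a\in\mathcal I:\|\mathsf A(a-a^0)\|\le\varepsilon/2\}.$$

This set has positive volume. When $N=0$, we give it volume one. Define two events, each depending only on $p_1,\dots,p_L$:

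$$\mathcal U=\big\{p\in\mathcal R:\ \|F(a^0,\tilde b)+\mathsf A(a-a^0)\|\le3\varepsilon\big\},$$

$$\mathcal V=\big\{p:\ a\in\mathcal K,\ \ p_l\in I_l\big(\varepsilon/(8L\Lambda)\big)\text{ for }N<l\le L\big\}.$$

Parts (ii) and (iv) give $\{\|F\|\le2\varepsilon\}\subset\mathcal U$. On $\mathcal V$, part (iii) gives $\|F(a^0,b)\|\le3\varepsilon/16$, and part (iv) then gives $\|F(p)\|\le\varepsilon$. We now compare $\mathcal U$ and $\mathcal V$ under the product Beta law.

First fix $p_{N+1},\dots,p_L$, and let $a,a'$ lie in the corresponding section of $\mathcal U$. Then $a-a'\in2(\mathcal I-a^0)$ and $\|\mathsf A(a-a')\|\le6\varepsilon$. So $a-a'\in12(\mathcal K-a^0)$, and the section has volume at most $12^N\mathrm{vol}(\mathcal K)$.

Next consider the coordinates $N<l\le L$. For $x\in[0,1]$ and $0<t\le1$, a $\mathrm{Beta}(\gamma_1,\gamma_2)$ law gives $[x-t,x+t]$ a mass comparable to

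$$t\,(x+t)^{\gamma_1-1}(1-x+t)^{\gamma_2-1}.$$

Hence $\beta_l(I_l(R\delta))\le CR^C\beta_l(I_l(\delta))$ for all $R\ge1$ and $\delta>0$. We apply this with $R=8L\Lambda^2$ to at most $2J$ coordinates.

Combining the two comparisons with Theorem 4.1 in dimension $L$, we obtain $\Pi(\mathcal V)>0$ and

$$\frac{\Pi(\mathcal U)}{\Pi(\mathcal V)}\le C^L\,12^N\big(CL\Lambda^2\big)^{CJ}\le e^{Ck}.$$

The last step uses $L\le Ck$, $J\le C\sqrt k$ and $\log\Lambda\le C\sqrt k$. This proves (13). ∎

### C.3 Proof of Theorem 4.3

We follow the testing method of Le Cam (1973), Birgé (1983) and Ghosal, Ghosh and van der Vaart (2000). Write $\kappa_n=\kappa_n(G)$. The only property of the data that we use is

$$\mathbb E\prod_{i=1}^n\psi(X_i)\le\Big(\int\psi f_G\Big)^n\qquad\text{for }\psi\ge0,\tag{14}$$

which follows from the inequality between geometric and arithmetic means. Let $\varepsilon=t\varepsilon_n$ with $t\ge1$, and consider the shell $\mathcal S=\{P:\varepsilon<d(P,G)\le2\varepsilon\}$.

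**Covering.** Let $\{P_j\}$ be any $\varepsilon/64$-separated subset of $\mathcal S$. The balls $B(P_j,\varepsilon/200)$ are disjoint and lie in $B(G,3\varepsilon)$, which in turn lies in every $B(P_j,5\varepsilon)$. Lemma B.2 gives $\kappa(P_j,\varepsilon/200)\le C\kappa_n$. By Theorem 4.2,

$$\Pi\big(B(P_j,\varepsilon/200)\big)\ge e^{-C\kappa_n}\,\Pi\big(B(G,3\varepsilon)\big).$$

So there are at most $e^{C\kappa_n}$ points $P_j$. Taking a maximal such set, the balls $B_j=B(P_j,\varepsilon/64)$ cover $\mathcal S$.

**Tests.** Fix $j$. Put $f_1=f_{P_j}$, $\bar f=(f_1+f_G)/2$ and $\psi=(\bar f/f_G)^{1/2}$. The Hellinger distance $\bar d$ between $\bar f$ and $f_G$ is at least $d(P_j,G)/4>\varepsilon/4$. Let $\rho=\int\psi f_G=1-\bar d^2/2$. By Jensen's inequality,

$$\int\frac{f_1}\psi=2\rho-\int\frac{f_G}\psi\le2\rho-\frac1\rho\le\rho.$$

Moreover, $|1/\psi-1|\le1$ and $\int f_1(1/\psi-1)^2\le2\bar d^2$. For $P\in B_j$, write

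$$f_P-f_1=(\sqrt{f_P}-\sqrt{f_1})^2+2\sqrt{f_1}\,(\sqrt{f_P}-\sqrt{f_1}).$$

Since $d(P,P_j)\le\bar d/16$, the Cauchy–Schwarz inequality gives $\int(f_P-f_1)(1/\psi-1)\le\bar d^2/4$. Thus

$$\int\psi f_G\le e^{-\varepsilon^2/64},\qquad\int\frac{f_P}{\psi}\le e^{-\varepsilon^2/64}\quad\text{for all }P\in B_j.\tag{15}$$

**The denominator.** Let $\mathcal L(P)=\prod_i(f_P/f_G)(X_i)$ and $Z=\int\mathcal L\,d\Pi$. For $P\in B(G,\varepsilon_n)$, (14) and Lemma B.1 give

$$\mathbb E\,\mathcal L(P)^{-1}\le\big(1+\chi(G,P)^2\big)^n\le e^{C\kappa_n}.$$

Put $z=\Pi(B(G,\varepsilon_n))\,e^{-n\varepsilon^2/128}$. Restrict the integral defining $Z$ to $B(G,\varepsilon_n)$, and apply the Jensen and Markov inequalities. This yields

$$\mathbb P(Z<z)\le e^{C\kappa_n-n\varepsilon^2/128}.$$

**Conclusion.** With $\Psi=\prod_i\psi(X_i)$, we have

$$\Pi(B_j\mid X)\le\mathbf 1\{\Psi\ge1\}+\mathbf 1\{Z<z\}+\frac1{z\Psi}\int_{B_j}\mathcal L\,d\Pi.$$

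By (14) and (15), the first term has mean at most $e^{-n\varepsilon^2/64}$. By the same bounds and Theorem 4.2, the third has mean at most

$$\frac{\Pi(B(G,3\varepsilon))}{\Pi(B(G,\varepsilon_n))}\,e^{-n\varepsilon^2/128}\le(6t)^{C\kappa_n}e^{-n\varepsilon^2/128}.$$

Summing over $j$ and using $n\varepsilon^2=t^2\kappa_n$ gives

$$\mathbb E\,\Pi(\mathcal S\mid X)\le\exp\big\{\kappa_n\big(C+C\log t-t^2/128\big)\big\}.$$

Summing over the shells with parameters $t,2t,4t,\dots$ proves the tail bound for $t\ge C$. Integrating it gives $\mathbb E\int d(P,G)^4\,\Pi(dP\mid X)\le C\varepsilon_n^4$. The bounds for $\bar P$ follow because $P\mapsto d(P,G)^2$ is convex. ∎

### C.4 Proof of Theorem 4.4 (Empirical Bayes)

Put $\mathcal E(P,G)=\int(\tau_P-\tau_G)^2f_G$. The next lemma is a local form of the regret–Hellinger inequality of Chen and Wu (2026). The reduction to a derivative and the Bernstein inequality (16) follow their method. The new point is that the polynomial degree can be taken proportional to $\kappa(G,\varepsilon)$.

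**Lemma C.1.** If $d(P,G)\le\varepsilon$, then $\mathcal E(P,G)\le C\kappa(G,\varepsilon)\,\varepsilon^2$.

*Proof.* Let $g=(f_P-f_G)/\phi$, so that $\|g\|\le C\varepsilon$. Differentiating gives $\phi g'=\tau_Pf_P-\tau_Gf_G$. Hence $(\tau_P-\tau_G)f_G=\phi\,(g'-\tau_Pg)$, and

$$\mathcal E(P,G)^{1/2}\le\|g'\|+M\|g\|.$$

We first show that every polynomial $T$ of degree at most $K\ge1$ satisfies

$$\|T'\|\le C\sqrt K\,\|T\|.\tag{16}$$

Let $\pi_j$ be the orthonormal polynomials of $\omega$, with recurrence coefficients $a_j=\langle x\pi_j,\pi_{j-1}\rangle>0$. We have $-(\log\omega)'=x+\tau_G$. Integration by parts gives, for $i<j$,

$$\langle\pi_j',\pi_i\rangle=a_j\mathbf 1\{i=j-1\}+\langle\tau_G\pi_j,\pi_i\rangle .$$

Comparing leading coefficients shows that $\langle\pi_j',\pi_{j-1}\rangle=j/a_j$. So $a_j\le j/a_j+M$, and thus $a_j\le\sqrt j+M$. By Bessel's inequality, the matrix with entries $\langle\tau_G\pi_j,\pi_i\rangle\mathbf 1\{i<j\le K\}$ has Hilbert–Schmidt norm at most $M\sqrt K$. This proves (16).

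Now let $k=\kappa(G,\varepsilon)$ and write $g=\sum_ly_l\mathsf e_l$. Using Lemma B.2 for $j\le k$ and (2) for $j>k$, we get

$$\bar r_j^0|\Delta_j|\le C\varepsilon\,e^{M\sqrt k}\,2^{k-j}\qquad\text{for all }j.$$

Telescoping with (6) yields $|y_l|\le C\varepsilon\,2^{k-l}e^{M\sqrt k+C\sqrt l}$.

Take $K=\lceil C'k\rceil$ with $C'$ a large constant. By (5) and $\mathsf e_l'=\sqrt l\,\mathsf e_{l-1}$, the tail $\sum_{l>K}y_l\mathsf e_l$ and its derivative both have norm at most $\varepsilon$. The remaining polynomial has norm at most $C\varepsilon$. Applying (16) to it gives $\|g'\|\le C\sqrt k\,\varepsilon$. ∎

Taking $\varepsilon=\max\{d(P,G),n^{-1/2}\}$ in the lemma, we obtain for all $P,G\in\mathcal P$

$$\mathcal E(P,G)\le C\kappa_n(G)\big(d(P,G)^2+1/n\big).\tag{17}$$

In the empirical Bayes setting, $\mathbb E[\theta_i\mid X]=\tau_G(X_i)$, and $X_i$ is independent of $\bar P_{-i}$. By (1),

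$$\mathrm{Reg}_n^{\rm EB}(G)=\sum_{i=1}^n\mathbb E\,\mathcal E(\bar P_{-i},G).$$

Apply (17), and then Theorem 4.3 with $n-1$ observations. Since $\kappa_{n-1}(G)\le\kappa_n(G)$, each term is at most $C\kappa_n(G)^2/n$. ∎

### C.5 Proof of Theorem 4.5 (Compound)

Write $G=G_\theta$ and $\theta^S=(\tau_G(X_i))_i$. In this proof $\|\cdot\|$ is the Euclidean norm.

The best equivariant rule $\theta^\star$ is the posterior mean under a uniformly random permutation of $\theta$. Since $\hat\theta$ is equivariant, orthogonality gives

$$\mathrm{Reg}_n^{\rm C}(\theta)=\mathbb E_\theta\|\hat\theta-\theta^\star\|^2\le2\,\mathbb E_\theta\|\hat\theta-\theta^S\|^2+2\,\mathbb E_\theta\|\theta^S-\theta^\star\|^2.$$

Greenshtein and Ritov (2009, Theorem 5.1 and Corollary 5.2) proved that, for normal means in a fixed bounded interval, the last expectation is bounded uniformly in $n$ and $\theta$. It remains to bound the first.

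The law of $X_{-i}$ depends on $i$, so we dominate all these laws by a single measure. Order the means so that $\theta_1\le\dots\le\theta_n$, as in Section 4 of Greenshtein and Ritov (2009). The $l$-th coordinate of $X_{-i}$ then has mean $\theta_l$ or $\theta_{l+1}$. So, for every $i$, the density of $X_{-i}$ with respect to the law of $X_{-n}$ is at most

$$W(x)=\prod_{l<n}\max\Big\{1,\frac{\phi_{\theta_{l+1}}(x_l)}{\phi_{\theta_l}(x_l)}\Big\}.$$

Under $\phi_{\theta_l}$, the $l$-th factor has $L^2$ norm at most

$$1+\big(e^{(\theta_{l+1}-\theta_l)^2}-1\big)^{1/2}\le1+C(\theta_{l+1}-\theta_l).$$

The gaps sum to at most $M$, so $\mathbb E_\theta W(X_{-n})^2\le C$. Using (1) and $\sum_i\phi_{\theta_i}=nf_G$, we get

$$\mathbb E_\theta\|\hat\theta-\theta^S\|^2\le n\,\mathbb E_\theta\big[W(X_{-n})\,\mathcal E(\bar P_{-n},G)\big]\le Cn\,\big(\mathbb E_\theta\,\mathcal E(\bar P_{-n},G)^2\big)^{1/2}.\tag{18}$$

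Let $G'=\frac1{n-1}\sum_{l<n}\delta_{\theta_l}$. Then $d(G',G)^2\le\int|f_{G'}-f_G|\le2/n$, and Lemma B.2 gives $\kappa_{n-1}(G')\le C\kappa_n(G)$. Theorem 4.3, applied to $X_{-n}$ and $G'$, therefore yields

$$\mathbb E_\theta\,d(\bar P_{-n},G)^4\le C\kappa_n(G)^2/n^2.$$

By (17), the right side of (18) is at most $C\kappa_n(G)^2$. ∎

### C.6 Proofs of Corollaries 4.1 and 4.2

Corollary 4.1 follows by inserting (3) into Theorems 4.3–4.5. Corollary 4.2 follows from Theorem 4.5 and the bound $\kappa_n(G_\theta)\le2s+1$. ∎

### C.7 Proof of Local Minimax Optimality (Proposition 4.1)

Write $\kappa_n=\kappa_n(G)$, and suppose first that $\kappa_n$ exceeds a large constant. Apply Lemma B.4 with $\varepsilon=\varepsilon_n/10$. If $k<\kappa_n$, then (2) gives

$$n^{-1/2}<\bar r^0_{\kappa_n-1}\le C\,2^{k-\kappa_n}\varepsilon.$$

So in all cases $k\ge\kappa_n-\log_2(C\sqrt{\kappa_n})$, and therefore $N\ge\kappa_n/2$.

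Let $\mathcal K$ be the set from Section C.2. For $a\in\mathcal K$, let $P_a$ have canonical moments $(a,b^0)$. Lemma B.4(iv) gives $\chi(P_a,G)\le\varepsilon$. Lemma B.2 then gives $\bar r_l^0|a_l-a_l^0|\le\Lambda\varepsilon/2$ for all $l\le N$.

Thus $\mathcal K$ does not meet the boundary of $\mathcal I$. By convexity, $\mathcal K$ is the whole set $\{a\in\mathbb R^N:\|\mathsf A(a-a^0)\|\le\varepsilon/2\}$. Since this set is bounded, $\|\mathsf A\,\cdot\|$ is a norm. By a volume comparison, $\mathcal K$ contains $2^N$ points at mutual distance at least $\varepsilon/4$ in this norm.

Let $P,P'$ correspond to two of these points. By Lemma B.4(iv),

$$\int\frac{(f_P-f_{P'})^2}{f_G}\ge\frac{\varepsilon^2}{64}.$$

Put $f^*=\max(f_P,f_{P'})$ and let $R\ge2$. Where $f^*\le Rf_G$, the integrand is at most $4R(\sqrt{f_P}-\sqrt{f_{P'}})^2$. Elsewhere it is at most $4R^{-1}(f^*-f_G)^2f^*/f_G^2$. Lemma B.1 therefore gives

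$$\frac{\varepsilon^2}{64}\le4R\,d(P,P')^2+\frac{C\varepsilon^2}R.$$

Choosing $R$ to be a large constant shows that $d(P,P')\ge c\varepsilon$.

We have found $2^N$ elements of $B(G,\varepsilon_n)$ that are $c\varepsilon_n$-separated. For each of them, the law of the sample has Kullback–Leibler divergence at most $n\varepsilon^2=\kappa_n/100\le N/50$ from $f_G^{\otimes n}$. Fano's inequality gives the claim.

It remains to treat bounded $\kappa_n$, where a lower bound of order $1/n$ suffices. Let $\vartheta\in\{0,M\}$ be an endpoint farthest from the mean of $G$, and put $P=(1-t)G+t\delta_\vartheta$. Then $\chi(P,G)\le Ct$ and $|m_1(P)-m_1(G)|\ge tM/2$. Lemmas B.1 and B.2 give $d(P,G)\ge ct$. Take $t$ to be a small constant multiple of $n^{-1/2}$, so that $P\in B(G,\varepsilon_n)$. Le Cam's two-point bound completes the proof. ∎
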